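\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate{label={\rm(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\TT}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Optimal adaptive finite elements for the $p(\cdot)$-Laplacian}
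\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze an adaptive method with piecewise affine finite elements for the system $-\mathrm{div}(|\nabla u|^{p(\cdot)-2}\nabla u)=f$ in any dimension. The exponent only needs to be log-H\"older continuous. The method converges linearly in the quasi-norm. For a small bulk parameter it is instance optimal for the sum of error and data oscillation, so it converges with optimal rates. The variation of the exponent is measured by the entropy of the discrete energy density. The results also hold for double phase problems.
\end{abstract}

\maketitle

\section{Introduction}

Variational integrals whose growth changes from point to point arise in homogenization~\cite{Zhi}, in models of electrorheological fluids~\cite{Ruz} and in image processing~\cite{CLR}. The basic example leads to the $p(\cdot)$-Laplace system
\begin{equation}\label{eq:pde}
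 -\mathrm{div}\big((\kappa+|\nabla u|)^{p(\cdot)-2}\nabla u\big)=f
 \quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded Lipschitz polyhedron, $u$ takes values in $\R^N$, and $\kappa\in[0,1]$. The customary hypothesis on $p\colon\overline\Omega\to(1,\infty)$ is log-H\"older continuity,
\begin{equation}\label{eq:log}
 |p(x)-p(y)|\le \frac{c}{\log(e+1/|x-y|)},
\end{equation}
see~\cite{DHHR}. Conforming methods need a condition of this kind: for merely continuous exponents, Lipschitz functions may fail to be dense in the energy space~\cite{BDSu}.

Following Barrett and Liu~\cite{BL}, errors are measured in the quasi-norm
\[
 \|F(\cdot,\nabla u)-F(\cdot,\nabla v)\|_2,\qquad
 F(x,Q)=(\kappa+|Q|)^{\frac{p(x)-2}2}Q .
\]
Breit, Diening and Schwarzacher~\cite{BDS} proved the a~priori rate $h^\alpha$ for $p\in C^{0,\alpha}$. Later a~priori results cover Crouzeix--Raviart elements~\cite{BK} and hybrid high-order methods~\cite{HM}. Such rates rest on regularity of $u$, which can be lost at re-entrant corners or where $p$ is rough. This calls for adaptive meshes.

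Let us recall what is known about adaptivity. For linear equations, convergence goes back to D\"orfler~\cite{Dor}, and optimal rates to~\cite{BDD,Ste07,CKNS}. Rough coefficients are treated in~\cite{BDN} by an outer loop that approximates the data. Diening, Kreuzer and Stevenson~\cite{DKS} proved the stronger property of instance optimality for the planar Poisson problem with a maximum marking strategy. For constant $p$, convergence is due to Veeser~\cite{Vee02}, linear convergence to Diening and Kreuzer~\cite{DK}, and optimal rates to Belenki, Diening and Kreuzer~\cite{BDK}. We know of no proof of linear convergence or of optimal rates for a variable exponent, even a smooth one.

There are two obstacles. First, Jensen's inequality for $t^{p(x)}$ holds only up to an additive error. Second, the discrete flux varies inside each element. Under~\eqref{eq:log} this variation need not be small relative to the flux, it depends nonlinearly on the discrete solution, and no fixed number of bisections reduces it by a fixed factor.

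In this paper we prove both properties for all exponents satisfying~\eqref{eq:log}. Let $\E(\T)$ be the total error on a mesh $\T$, that is, the least sum of quasi-norm error and data oscillation over the finite element space, see~\eqref{eq:total}. Our method produces meshes $\T_k$ and solutions $u_k$ whose error is at most $C\E(\T_k)$. Theorem~\ref{thm:linear} shows that
\[
 \E(\T_{k+j})\le Cq^j\,\E(\T_k)\qquad\text{for some }q<1 .
\]
For a small bulk parameter, Theorem~\ref{thm:instance} shows that every bisection mesh $\T$ satisfies
\begin{equation}\label{eq:main}
 \E(\T_k)\le C\,\E(\T)\qquad\text{if}\quad
 C(\#\T-\#\T_0)\le\#\T_k-\#\T_0 .
\end{equation}
This is instance optimality, and it strengthens the rate optimality of~\cite{BDK} also for constant $p$. If $p$ and $f$ are Lipschitz, then every rate $(\#\T)^{-s}$, $s\le1/n$, that bisection meshes can achieve for the quasi-norm error alone is achieved by the method (Corollary~\ref{cor:holder}). We need no fine initial mesh, no interior nodes and no coarsening, and the constants do not depend on $\kappa$. We do assume that discrete problems and integrals are computed exactly, and we count elements rather than operations.

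The first obstacle is removed by the shifted key estimate of~\cite{BDS}. In Section~\ref{sec:growth} we prove it, together with a dual version, for a general class of integrands. Its additive error becomes a higher order term of the estimator. For the second obstacle we use the \emph{entropy} of the energy density $|F(\cdot,\nabla u_k)|^2$. The entropy splits exactly along the bisection tree, and the part released by a refinement controls the part of the flux variation that the refined space can detect. This leads to the estimator of Section~\ref{sec:est} and to a bulk criterion on trees. In Section~\ref{sec:conv} we obtain~\eqref{eq:main} by comparing $\T_k$ with the finest common coarsening of $\T$ and a later iterate.

\section{Energies with variable growth}\label{sec:growth}

We write $\mean g_U$ for the mean of $g$ over $U$. If $U$ is a single point, this is the value of $g$ there. Primes denote derivatives in $t$. An exponent $m\ge2$ is fixed throughout.

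\begin{assumption}\label{ass}
Let $\ph(x,t)=\int_0^t\ph'(x,s)\,ds$, where $\ph'$ is continuous on $\overline\Omega\times[0,\infty)$ and $C^1$ in $t>0$.
\begin{enumerate}
\item There are $0<\gamma_1\le\gamma_2$ with $\gamma_1\le\ph'(x,1)\le\gamma_2$ and $\gamma_1\ph'\le t\ph''\le\gamma_2\ph'$.
\item For every $\Lambda\ge1$ there is $c_\Lambda$ such that
\[
 \ph(x,t)\le c_\Lambda\,\ph(y,t)\quad\text{if }\
 |x-y|^m\le\Lambda t\ \text{ and }\ |x-y|^n\ph(y,t)\le\Lambda .
\]
\end{enumerate}
\end{assumption}

Part (b) is a variant of the condition (A1) in~\cite{HH}.

\begin{remark}\label{rem:examples}
The system~\eqref{eq:pde} corresponds to $\ph'(x,t)=(\kappa+t)^{p(x)-2}t$. Then $\ph(x,t)/\ph(y,t)$ is comparable to $(\kappa+t)^{p(x)-p(y)}$. The restrictions in (b) give $|\log(\kappa+t)|\le c\log(e+1/|x-y|)$. So~\eqref{eq:log} implies Assumption~\ref{ass} for every $m$, uniformly in $\kappa$.

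Another example is the double phase integrand $t^p+a(x)t^q$ with $0\le a\in C^{0,\alpha}(\overline\Omega)$ and $1<p\le q\le p(1+\alpha/n)$. Here $|x-y|^nt^p\le\Lambda$ implies $|a(x)-a(y)|t^q\le c\,t^p$.
\end{remark}

For $Q\in\R^{N\times n}$ put
\[
 A(x,Q):=\frac{\ph'(x,|Q|)}{|Q|}\,Q,\qquad
 F(x,Q):=\sqrt{\frac{\ph'(x,|Q|)}{|Q|}}\;Q ,
\]
with value $0$ at $Q=0$. For matrices or matrix fields $P,Q$ put
\[
 D(P,Q;U):=\int_U|F(\cdot,P)-F(\cdot,Q)|^2\,dx,\qquad
 \varrho(U,Q):=\big\langle|F(\cdot,Q)|^2\big\rangle_U^{1/2},
\]
and $D(P,Q):=D(P,Q;\Omega)$. The shifted functions $\ph_a(x,\cdot)$, their conjugates $\ph_a^*(x,\cdot)$ and the function $\Psi(x,Q,t)$ are defined in Appendix~\ref{sec:app}. The facts listed there hold uniformly in $x$. For~\eqref{eq:pde} with $\kappa=0$ we have
\[
 \Psi(x,Q,t)=(|Q|^{p(x)-1}+t)^{\frac{p(x)}{p(x)-1}-2}\,t^2 .
\]

We assume $\int_\Omega\ph^*(\cdot,|f|)\,dx<\infty$. The constants in $\lesssim$ and $\sim$ may depend on this integral, on $n$, $N$, $m$, on the initial mesh and on the constants in Assumption~\ref{ass}. If a hypothesis contains $\lesssim$, the conclusion also depends on that constant.

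\subsection{Key estimates}

A \emph{cell of size $r$} is a compact set $U\subset\overline\Omega$ with $\diam U\lesssim r$ and $|U|\gtrsim r^n$. In particular $r\lesssim1$. A number $t\ge0$ is \emph{moderate} on $U$ if $\min_U\ph(\cdot,t)\lesssim|U|^{-1}$. A matrix is moderate if its norm is. Bounded numbers are moderate, and so is the sum of two moderate numbers.

\begin{lemma}[freezing]\label{lem:freeze}
Let $t$ be moderate on a cell $U$ of size $r$, let $x,y\in U$ and $\eps\in(0,1]$.
\begin{enumerate}
\item If $t\le\eps r^m$, then $\ph(x,t)\lesssim\eps r^m$.
\item If $t\ge\eps r^m$, then $\ph(x,t)\le c_\eps\,\ph(y,t)$.
\end{enumerate}
In particular $\max_U\ph(\cdot,t)\lesssim|U|^{-1}$, so $t$ is moderate on every cell in $U$.
\end{lemma}

\begin{proof}
We have $\ph(x,t)\lesssim t$ for $t\lesssim1$, which gives (a). For (b), apply Assumption~\ref{ass}(b) at a point where $\ph(\cdot,t)$ attains its minimum over $U$.
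\end{proof}

For $t^{p(x)}$, part (a) of the next lemma and the Poincar\'e inequality after it are due to~\cite{BDS}. For the unshifted versions see~\cite{DHHR,HH}.

\begin{lemma}[shifted key estimates]\label{lem:key}
Let $a$ be moderate on a cell $U$ of size $r$, and let $x\in U$.
\begin{enumerate}
\item If $\int_U\ph(\cdot,|g|)\lesssim1$, then
$\ph_a(x,\mean{|g|}_U)\lesssim\mean{\ph_a(\cdot,|g|)}_U+r^m$.
\item If $\int_U\ph^*(\cdot,|g|)\lesssim1$, then
$\ph_a^*(x,\mean{|g|}_U)\lesssim\mean{\ph_a^*(\cdot,|g|)}_U+r^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a<r^m$, we replace $a$ by $r^m$. By~\eqref{eq:shift} and Lemma~\ref{lem:freeze}(a) this causes an additive error $cr^m$. So let $a\ge r^m$. By~\eqref{eq:basic} and Lemma~\ref{lem:freeze}(b),
\begin{equation}\label{eq:comp}
 \ph_a(x,t)\sim\ph_a(y,t)\qquad\text{for all $y\in U$ and moderate $t$.}
\end{equation}
Put $G:=\mean{|g|}_U$.

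(a) Let $\psi(t):=\min_{y\in U}\ph_a(y,t)$. The quotient $\psi(t)/t$ is nondecreasing and $\psi(2t)\lesssim\psi(t)$. Hence $\psi$ is comparable to the convex function $\int_0^t\psi(s)s^{-1}ds$, and Jensen's inequality gives $\psi(G)\lesssim\mean{\ph_a(\cdot,|g|)}_U$. The same argument without shift shows that $G$ is moderate. Now use~\eqref{eq:comp}.

(b) Let $G>0$ and define $t_1$ by $\ph(x,t_1)=|U|^{-1}$. Then $t_1\gtrsim1$ is moderate and $a\lesssim t_1$. Young's inequality gives
\[
 Gt_1\le\mean{\ph^*(\cdot,|g|)+\ph(\cdot,t_1)}_U\lesssim\ph(x,t_1).
\]
Thus $G\lesssim\ph'(x,t_1)\sim\ph_a'(x,t_1)$. The solution $t$ of $\ph_a'(x,t)=G$ therefore satisfies $t\lesssim t_1$ and is moderate. By~\eqref{eq:comp} and~\eqref{eq:basic}, we have $\ph_a(y,t)\sim tG\sim\ph_a^*(x,G)$ for all $y\in U$. So we can absorb the first term on the right of
\[
 tG\le\delta\,\mean{\ph_a(\cdot,t)}_U+c_\delta\,\mean{\ph_a^*(\cdot,|g|)}_U .\qedhere
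\]
\end{proof}

\begin{lemma}[Poincar\'e inequality]\label{lem:poincare}
Let $a$ be moderate on a convex cell $U$ of size $r$, and let $w\in W^{1,1}(U;\R^N)$ with $\int_U\ph(\cdot,|\nabla w|)\lesssim1$. Then
\[
 \int_U\ph_a\Big(\cdot,\frac{|w-\mean w_U|}r\Big)dx
 \lesssim\int_U\ph_a(\cdot,|\nabla w|)\,dx+r^m|U| .
\]
\end{lemma}

\begin{proof}
For $x\in U$ the set $U_j(x):=\{y\in U:|y-x|\le2^{-j}\diam U\}$ is a cell of size $2^{-j}r$, by convexity. For almost every $x$,
\[
 \frac{|w(x)-\mean w_U|}r\lesssim\frac1r\int_U\frac{|\nabla w(y)|}{|x-y|^{n-1}}\,dy
 \lesssim\sum_{j\ge0}2^{-j}\mean{|\nabla w|}_{U_j(x)} .
\]
Apply the convex function $\ph_a(x,\cdot)$, and then Lemma~\ref{lem:key}(a) on each $U_j(x)$. Finally integrate in $x$ and use $\int_U\mean{|g|}_{U_j(x)}\,dx\lesssim\int_U|g|$.
\end{proof}

\begin{lemma}[constant matrices]\label{lem:const}
Let $P,Q$ be moderate on a cell $U$ of size $r$, and let $x,y\in U$ and $\delta>0$. Let each of $V,V'\subset U$ be a point or a set of positive measure. Then
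\begin{equation}\label{eq:move}
 |F(x,P)-F(x,Q)|^2\le c_\delta|F(y,P)-F(y,Q)|^2+\delta r^m
\end{equation}
and
\begin{multline}\label{eq:flux}
 \ph_{|Q|}^*\big(x,|\mean{A(\cdot,Q)}_V-\mean{A(\cdot,P)}_{V'}|\big)\\
 \lesssim|\varrho(V,Q)-\varrho(V',P)|^2+|F(x,Q)-F(x,P)|^2+r^m .
\end{multline}
\end{lemma}

\begin{proof}
Let $t:=|P|+|Q|>0$. By~\eqref{eq:hammer}, the left side of~\eqref{eq:move} is comparable to $\ph(x,t)t^{-2}|P-Q|^2$. So~\eqref{eq:move} follows from Lemma~\ref{lem:freeze} with $\eps$ a small multiple of $\delta$.

For~\eqref{eq:flux} it suffices to bound $\ph_{|Q|}^*(x,\tau_i)$ for
\[
 \tau_1:=|\mean{A(\cdot,Q)}_V-\mean{A(\cdot,Q)}_{V'}|,\qquad
 \tau_2:=\mean{|A(\cdot,Q)-A(\cdot,P)|}_{V'} .
\]
Suppose that $i=1$ and $|Q|\le r^m$, or that $i=2$ and $t\le r^m$. Lemma~\ref{lem:freeze}(b) for the number $r^m$ gives $\tau_i\lesssim\ph'(x,r^m)$. Then~\eqref{eq:shift} and~\eqref{eq:basic} give $\ph_{|Q|}^*(x,\tau_i)\lesssim\ph(x,r^m)\lesssim r^m$.

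If $t>r^m$, then~\eqref{eq:Adiff} and Lemma~\ref{lem:freeze}(b) give $\tau_2\sim|A(x,Q)-A(x,P)|$. Hence $\ph_{|Q|}^*(x,\tau_2)\sim|F(x,Q)-F(x,P)|^2$.

If $|Q|>r^m$, then $|F(\cdot,Q)|\sim|F(x,Q)|$ on $U$. We use the identity $A(\cdot,Q)=|F(\cdot,Q)|^2Q/|Q|^2$. It shows that $\tau_1=\lambda\ph'(x,|Q|)$ with
\[
 \lambda=\frac{|\varrho(V,Q)^2-\varrho(V',Q)^2|}{|F(x,Q)|^2}
 \sim\frac{|\varrho(V,Q)-\varrho(V',Q)|}{|F(x,Q)|}\lesssim1 .
\]
By~\eqref{eq:quad}, $\ph_{|Q|}^*(x,\tau_1)\sim|\varrho(V,Q)-\varrho(V',Q)|^2$. It remains to note that $|\varrho(V',Q)-\varrho(V',P)|^2\le\mean{|F(\cdot,Q)-F(\cdot,P)|^2}_{V'}$ and to use~\eqref{eq:move}.
\end{proof}

\subsection{Entropy of the energy density}

For a cell $U$ and a matrix $Q\ne0$ we define
\[
 \Ent(U,Q):=\int_U|F(x,Q)|^2\log\frac{|F(x,Q)|^2}{\varrho(U,Q)^2}\,dx ,
\]
and $\Ent(U,0):=0$. The entropy vanishes if $\ph$ does not depend on $x$.

\begin{lemma}[entropy]\label{lem:ent}
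Let $P,Q$ be moderate on a cell $U$ of size $r$.
\begin{enumerate}
\item With $X:=\int_U(|F(\cdot,Q)|-\varrho(U,Q))^2dx$ we have
\[
 X\le\Ent(U,Q)\lesssim X+r^m|U| .
\]
\item If $U$ is divided into finitely many non-overlapping cells $L$, then
\[
 \sum_L|L|\,\big(\varrho(L,Q)-\varrho(U,Q)\big)^2\le\Ent(U,Q)-\sum_L\Ent(L,Q).
\]
\item For every $\delta>0$,
\[
 \Ent(U,P)\le(1+\delta)\Ent(U,Q)+\delta r^m|U|+c_\delta D(P,Q;U).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $s,t>0$ let $H(s,t):=(2s^2\log(s/t)-s^2+t^2)^{1/2}$. From $\log(s/t)\ge1-t/s$ we get $H(s,t)\ge|s-t|$. Moreover, $H(s,1)$ is $|s-1|$ times a smooth positive function, and $H$ is homogeneous of degree one. So $H$ is Lipschitz on each cone $\{C^{-1}\le s/t\le C\}$. For $Q\ne0$ a direct computation gives
\begin{align*}
 \Ent(U,Q)&=\int_UH\big(|F(\cdot,Q)|,\varrho(U,Q)\big)^2dx,\\
 \Ent(U,Q)-\sum_L\Ent(L,Q)&=\sum_L|L|\,H\big(\varrho(L,Q),\varrho(U,Q)\big)^2 .
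\end{align*}
This proves (b) and the lower bound in (a). The inequality $\log s\le s$ gives
\begin{equation}\label{eq:entmax}
 \Ent(U,Q)\le|U|\max_U|F(\cdot,Q)|^2 .
\end{equation}
For $|Q|\le r^m$ the upper bound in (a) follows from this and Lemma~\ref{lem:freeze}(a). For $|Q|>r^m$ the arguments of $H$ lie in a fixed cone by Lemma~\ref{lem:freeze}(b), and there $H(s,t)\lesssim|s-t|$.

For (c), let $\eps$ be a small multiple of $\delta$. If $|P|\le\eps r^m$, then~\eqref{eq:entmax} gives $\Ent(U,P)\le\delta r^m|U|$. Now let $|P|>\eps r^m$. If $|Q|\le|P|/2$, then~\eqref{eq:entmax}, Lemma~\ref{lem:freeze}(b) and~\eqref{eq:hammer} give
\[
 \Ent(U,P)\le c_\eps\int_U|F(\cdot,P)|^2dx\le c_\eps' D(P,Q;U).
\]
If $|Q|>|P|/2$, the arguments of $H$ for both matrices lie in a cone depending on $\eps$. Since $|U|\,|\varrho(U,P)-\varrho(U,Q)|^2\le D(P,Q;U)$, the triangle inequality in $L^2(U)$ yields
\[
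 \Ent(U,P)^{1/2}\le\Ent(U,Q)^{1/2}+c_\eps D(P,Q;U)^{1/2}.
\]
Squaring proves (c).
\end{proof}

\section{Interpolation and error estimates}\label{sec:est}

Let $\T_0$ be a conforming triangulation of $\Omega$ by closed simplices that satisfies the matching condition of~\cite[Section~4]{Ste08}. Let $\TT$ be the set of conforming triangulations obtained from $\T_0$ by newest vertex bisection. They are uniformly shape regular, and a bisection halves the volume.

For $K\in\T\in\TT$ let $h_K:=|K|^{1/n}$. Let $N_K$ be the set of elements of $\T$ that meet $K$, and let $S_K$ be their union. Then $\#N_K\lesssim1$, and $K$ and $S_K$ are cells of size $h_K$. A face always has dimension $n-1$. As $\Omega$ is Lipschitz, the elements around a vertex are connected through interior faces.

Let $\B(\T)$ be the set of simplices that are bisected on the way from $\T_0$ to $\T$. We write $|\T|:=\#\B(\T)=\#\T-\#\T_0$, and $\T\le\T'$ if $\B(\T)\subset\B(\T')$. The union of $\B(\T_1)$ and $\B(\T_2)$ defines the overlay $\T_1\vee\T_2$, which belongs to $\TT$ by~\cite[Lemma~3.7]{CKNS}. Their intersection defines a partition $\T_1\wedge\T_2\subset\T_1\cup\T_2$.

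This partition also belongs to $\TT$. Indeed, let $K_1\in\T_1$ and $K_2\in\T_2$ be two of its elements that meet. Since $K_2$ is a union of elements of $\T_1$, the convex set $K_1\cap K_2$ is a union of subsimplices of $K_1$. Hence it is a subsimplex of $K_1$, and by symmetry also of $K_2$.

A \emph{forest over $\T$} is a finite set $\M$ of simplices, each of which is an element of $\T$ or a child of a member of $\M$. To \emph{refine $\T$ by $\M$}, we bisect the members of $\M$, parents first, and restore conformity after each bisection. Members that are already bisected are skipped. If $\T_{j+1}$ arises in this way from $\T_j$ and $\M_j$ for $0\le j<k$, then the closure estimate of~\cite{BDD} and~\cite[Theorem~6.1]{Ste08} gives
\begin{equation}\label{eq:closure}
 |\T_k|\lesssim\sum_{j<k}\#\M_j .
\end{equation}

Let $W$ be the space of all $w\in W_0^{1,1}(\Omega;\R^N)$ with $\int_\Omega\ph(\cdot,|\nabla w|)<\infty$. Let $V(\T)\subset W$ consist of the continuous, piecewise affine functions, and put
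\[
 J(w):=\int_\Omega\ph(\cdot,|\nabla w|)-f\cdot w\,dx .
\]
If $\int\ph(\cdot,|\nabla w|)\le1$, then $\|w\|_1\lesssim1$, and Lemma~\ref{lem:poincare} on the elements of $\T_0$ gives $\int\ph(\cdot,|w|)\lesssim1$. By Young's inequality and scaling, all $w\in W$ satisfy
\[
 \int_\Omega|f|\,|w|\,dx\lesssim\Big(1+\int_\Omega\ph(\cdot,|\nabla w|)\,dx\Big)^{\frac1{1+\gamma_1}} .
\]
Therefore $J$ has unique minimizers $u\in W$ and $u_\T\in V(\T)$, and
\begin{equation}\label{eq:bound}
 \int_\Omega\ph(\cdot,|\nabla u|)+\ph(\cdot,|\nabla u_\T|)\,dx\lesssim1 .
\end{equation}
They solve $-\mathrm{div}A(\cdot,\nabla u)=f$ and its Galerkin discretization. Hence~\eqref{eq:hammer} gives, for $w\in W$ and $v\in V(\T)$,
\begin{equation}\label{eq:energy}
 J(w)-J(u)\sim D(\nabla w,\nabla u),\qquad
 J(v)-J(u_\T)\sim D(\nabla v,\nabla u_\T).
\end{equation}
In particular $D(\nabla u,\nabla u_\T)\lesssim D(\nabla u,\nabla v)$.

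The Scott--Zhang operator $I_\T\colon W\to V(\T)$, see~\cite{SZ}, satisfies
\begin{equation}\label{eq:SZ}
 \mean{|w-I_\T w|}_K\lesssim h_K\mean{|\nabla w|}_{S_K},\qquad
 \big|\nabla I_\T w|_K-Q\big|\lesssim\mean{|\nabla w-Q|}_{S_K}
\end{equation}
for all matrices $Q$. Given $\T'\ge\T$, we can arrange that $I_\T w=w$ on the elements of $\T\cap\T'$ for all $w\in V(\T')$. It suffices to average over a face of an element of $\T\cap\T'$ at every interior vertex that belongs to such an element.

\subsection{The estimator}

A matrix field $Q$ is \emph{admissible} on $\T$ if it has a constant value $Q_K$ on each $K\in\T$ and $\int_\Omega\ph(\cdot,|Q|)\lesssim1$. Then $Q_L$ is moderate on $S_K$ for all $L\in N_K$. Let $\varrho_\T(Q)$ be the function with value $\varrho(K,Q_K)$ on $K$, and let $\jump\cdot$ denote the jump across a face. We define
\begin{equation}\label{eq:eta}
\begin{aligned}
 \eta_\T^2(K,Q):={}&h_K\int_{\partial K\cap\Omega}|\jump{F(\cdot,Q)}|^2+|\jump{\varrho_\T(Q)}|^2\,ds\\
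 &+\int_K\Psi(\cdot,Q_K,h_K|f|)\,dx+h_K^m|K| .
\end{aligned}
\end{equation}
If the argument of $\eta_\T^2$ or $\Ent$ is a set of elements, we sum over this set. The estimator is given by
\[
 \mu(\T,Q)^2:=\eta_\T^2(\T,Q)+\Ent(\T,Q),\qquad\mu(\T):=\mu(\T,\nabla u_\T).
\]

We distribute $\mu(\T)^2$ over the elements of $\T$ and their descendants. For such a simplex $L$ with children $L',L''$, and for $Q=\nabla u_\T$, let
\[
 \omega_\T(L):=\Ent(L,Q)-\Ent(L',Q)-\Ent(L'',Q)+
 \begin{cases}\eta_\T^2(L,Q)&\text{if }L\in\T,\\0&\text{otherwise.}\end{cases}
\]
These weights are nonnegative by Lemma~\ref{lem:ent}(b). Their sum is $\mu(\T)^2$, because $F(\cdot,Q_K)$ is continuous, so that the total entropy of the $j$-th generation tends to zero. We write $\omega_\T(\M)$ for the weight of a forest $\M$.

Each $L\in N_K$ is joined to $K$ by a chain of face neighbors in $N_K$. Applying~\eqref{eq:move} on $S_K$ to each link of the chain, we obtain for admissible $Q$
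\begin{equation}\label{eq:patch}
 D(Q,Q_K;S_K)+\sum_{L\in N_K}D(Q_L,Q_K;S_K)\lesssim\eta_\T^2(N_K,Q).
\end{equation}

\begin{lemma}[change of the field]\label{lem:pert}
Let $P,Q$ be admissible on $\T$ and $\delta>0$. Then
\begin{align*}
 \eta_\T^2(\T,P)&\le(1+\delta)\,\eta_\T^2(\T,Q)+c_\delta D(P,Q),\\
 \Ent(\T,P)&\le\Ent(\T,Q)+\delta\,\mu(\T,Q)^2+c_\delta D(P,Q).
\end{align*}
\end{lemma}

\begin{proof}
The second estimate follows from Lemma~\ref{lem:ent}(c). For the first, let $\eps>0$. By~\eqref{eq:move} and $|L|\,|\varrho(L,P)-\varrho(L,Q)|^2\le D(P,Q;L)$,
\begin{multline*}
 h_K\int_{\partial K\cap\Omega}|\jump{F(\cdot,P)-F(\cdot,Q)}|^2+|\jump{\varrho_\T(P)-\varrho_\T(Q)}|^2\,ds\\
 \le c_\eps D(P,Q;S_K)+\eps h_K^m|K| .
\end{multline*}
We treat the jump terms in~\eqref{eq:eta} with $(s+t)^2\le(1+\delta)s^2+(1+\delta^{-1})t^2$ and choose $(1+\delta^{-1})\eps=\delta$. The term with $f$ is covered by Lemma~\ref{lem:Psi}(c).
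\end{proof}

\begin{lemma}[change of the mesh]\label{lem:refine}
Let $\T\le\T'$, let $Q$ be admissible on $\T$, and put $\Gamma:=\Ent(\T,Q)-\Ent(\T',Q)$ and $\lambda:=1-2^{-1/n}$. Then for every $\delta>0$
\begin{align}
 \eta_{\T'}^2(\T',Q)&\le(1+\delta)\,\eta_\T^2(\T,Q)-\lambda\,\eta_\T^2(\T\setminus\T',Q)+c_\delta\Gamma,\label{eq:reduce}\\
 \eta_\T^2(\T\cap\T',Q)&\lesssim\eta_{\T'}^2(\T',Q)+\Gamma .\label{eq:keep}
\end{align}
\end{lemma}

\begin{proof}
Define $\tilde\eta^2(L)$, $L\in\T'$, like $\eta_{\T'}^2(L,Q)$, but with $\varrho_\T(Q)$ in place of $\varrho_{\T'}(Q)$. For $K\in\T\cap\T'$ we have $\tilde\eta^2(K)=\eta_\T^2(K,Q)$. Inside an element $K\in\T\setminus\T'$ no jumps occur, and $h_L\le2^{-1/n}h_K$ for $L\subset K$. With Lemma~\ref{lem:Psi}(b) this gives $\sum_{L\subset K}\tilde\eta^2(L)\le(1-\lambda)\eta_\T^2(K,Q)$. By Lemma~\ref{lem:ent}(b),
\[
 \sum_{L\in\T'}h_L\int_{\partial L\cap\Omega}|\jump{\varrho_{\T'}(Q)-\varrho_\T(Q)}|^2ds
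 \lesssim\|\varrho_{\T'}(Q)-\varrho_\T(Q)\|_2^2\le\Gamma .
\]
Both claims now follow from the triangle inequality and Young's inequality.
\end{proof}

\subsection{Upper and lower bounds}

For $\T\le\T'$ we define a forest over $\T$ by
\[
 \RR(\T,\T'):=\big(\B(\T')\setminus\B(\T)\big)\cup\bigcup_{K\in\T\setminus\T'}N_K .
\]
It has at most $c(|\T'|-|\T|)$ members. For $Q=\nabla u_\T$, the entropy parts of the weights of $\B(\T')\setminus\B(\T)$ add up to the number $\Gamma$ of Lemma~\ref{lem:refine}.

\begin{lemma}[reliability]\label{lem:rel}
For $\T\le\T'$ we have
\[
 D(\nabla u_{\T'},\nabla u_\T)\lesssim\omega_\T(\RR(\T,\T')),\qquad
 D(\nabla u,\nabla u_\T)\lesssim\mu(\T)^2 .
\]
\end{lemma}

\begin{proof}
Let $Q:=\nabla u_\T$, $w:=u_{\T'}-u_\T$ and $z:=w-I_\T w$. Then $z$ vanishes on $\partial\Omega$ and on the elements of $\T\cap\T'$. Let $\sigma$ and $\sigma'$ be the elementwise means of $A(\cdot,Q)$ on $\T$ and $\T'$. The discrete equations and the fact that $\nabla z$ is constant on the elements of $\T'$ give
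\[
 D(\nabla u_{\T'},Q)\sim\int_\Omega f\cdot z-A(\cdot,Q):\nabla z\,dx
 =\int_\Omega f\cdot z-(\sigma'-\sigma):\nabla z-\sigma:\nabla z\,dx .
\]
On $K\in\T\setminus\T'$ put
\begin{align*}
 \zeta&:=|\nabla w|+\mean{|\nabla w|}_{S_K}+h_K^{-1}|w-\mean w_K|,\\
 \tau&:=h_K|f|+|\sigma'-\sigma|+\max_L|\sigma_K-\sigma_L| ,
\end{align*}
where $L$ runs through the face neighbors of $K$ in $\T$. By~\eqref{eq:SZ} we have $|\nabla z|+h_K^{-1}|z|\lesssim\zeta$ on $K$. The trace inequality gives $\int_{\partial K}|z|\lesssim\int_K\zeta$. We integrate $\sigma:\nabla z$ by parts on each element and use~\eqref{eq:young}. This yields
\begin{equation}\label{eq:rel1}
 D(\nabla u_{\T'},Q)\le c\sum_{K\in\T\setminus\T'}\int_K\tau\zeta
 \le\sum_{K\in\T\setminus\T'}\int_Kc_\delta\,\ph_{|Q_K|}^*(\cdot,\tau)+\delta\,\ph_{|Q_K|}(\cdot,\zeta).
\end{equation}
By~\eqref{eq:bound}, Lemmas~\ref{lem:key}(a) and~\ref{lem:poincare} apply to $w$. Together with~\eqref{eq:shift} and~\eqref{eq:patch} they give
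\begin{align*}
 \int_K\ph_{|Q_K|}(\cdot,\zeta)
 &\lesssim\int_{S_K}\ph_{|Q_K|}(\cdot,|\nabla w|)+h_K^m|K|\\
 &\lesssim D(\nabla u_{\T'},Q;S_K)+\eta_\T^2(N_K,Q).
\end{align*}
For the first summand of $\tau$ we use Lemma~\ref{lem:Psi}(a). For the other two we use~\eqref{eq:flux} with $V=K$, where $V'$ is an element of $\T'$ inside $K$ or a face neighbor of $K$. With~\eqref{eq:patch} we obtain
\[
 \int_K\ph_{|Q_K|}^*(\cdot,\tau)\lesssim\eta_\T^2(N_K,Q)+\int_K|\varrho_{\T'}(Q)-\varrho_\T(Q)|^2 .
\]
By Lemma~\ref{lem:ent}(b), the last integrals add up to at most $\Gamma$. Choosing $\delta$ small in~\eqref{eq:rel1} proves the first claim.

For the second claim we repeat the argument with $u$ in place of $u_{\T'}$, with $\sigma'=A(\cdot,Q)$, and with sums over all of $\T$. The elements of $\T'$ are replaced by points, so $\varrho_{\T'}(Q)$ becomes $|F(\cdot,Q)|$. The last integral is then at most $\Ent(K,Q)$ by Lemma~\ref{lem:ent}(a).
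\end{proof}

The next lemma compares $u_\T$ with fields that need not be gradients. It uses the local interpolation argument of~\cite{DR,BDS}. For $p=2$, comparisons with discontinuous approximations were studied in~\cite{Vee16}.

\begin{lemma}[best approximation]\label{lem:best}
Every admissible field $Q$ on $\T$ satisfies
\[
 \mu(\T)^2\lesssim D(\nabla u,Q)+\mu(\T,Q)^2 .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:bound} and Lemma~\ref{lem:freeze}, we have $\int_{S_K}\ph(\cdot,|\nabla u-Q_K|)\lesssim1$. So~\eqref{eq:hammer}, \eqref{eq:SZ}, Lemma~\ref{lem:key}(a) and~\eqref{eq:patch} give
\begin{align*}
 D(\nabla I_\T u,Q;K)&\lesssim\int_K\ph_{|Q_K|}\big(\cdot,\mean{|\nabla u-Q_K|}_{S_K}\big)\,dx\\
 &\lesssim D(\nabla u,Q_K;S_K)+h_K^m|K|
 \lesssim D(\nabla u,Q;S_K)+\eta_\T^2(N_K,Q).
\end{align*}
Hence $D(\nabla u,\nabla u_\T)\lesssim D(\nabla u,\nabla I_\T u)\lesssim D(\nabla u,Q)+\mu(\T,Q)^2$. The same bound follows for $D(\nabla u_\T,Q)$, and Lemma~\ref{lem:pert} completes the proof.
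\end{proof}

For $v\in V(\T)$ and $Q=\nabla v$ we define the data oscillation by
\begin{align*}
 \osc^2(K,v):={}&\min_{s\ge0}\int_{S_K}\big(|F(x,Q_K)|-s\big)^2dx\\
 &+\min_{f_0\in\R^N}\int_K\Psi(\cdot,Q_K,h_K|f-f_0|)\,dx+h_K^m|K| ,
\end{align*}
and $\osc^2(\T,v):=\sum_K\osc^2(K,v)$. The matrix $Q_K$ in the first term is fixed, so this term only measures the dependence of $\ph$ on $x$. The second term corresponds to the oscillation in~\cite{DK,BDK}. The \emph{total error} is given by
\begin{equation}\label{eq:total}
 \E(\T)^2:=\inf_{v\in V(\T)}\big(D(\nabla u,\nabla v)+\osc^2(\T,v)\big).
\end{equation}

\begin{lemma}[efficiency]\label{lem:eff}
If $v\in V(\T)$ and $Q=\nabla v$ is admissible, then
\[
 \osc^2(\T,v)\lesssim\mu(\T,Q)^2\lesssim D(\nabla u,Q)+\osc^2(\T,v).
\]
\end{lemma}

\begin{proof}
For the first inequality take $f_0=0$ and $s=\varrho(K,Q_K)$. On $L\in N_K$ we pass from $|F(\cdot,Q_K)|$ to $|F(\cdot,Q_L)|$ by~\eqref{eq:patch}, then to $\varrho(L,Q_L)$ by Lemma~\ref{lem:ent}(a), and then to $s$ along the jumps of $\varrho_\T(Q)$.

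For the second inequality put $X_K:=D(\nabla u,Q;K)+\osc^2(K,v)$. The choice $s=0$, $f_0=0$ shows that $X_K\lesssim1$. From now on let $s$ and $f_0$ be the minimizers. For $V\subset S_K$, the triangle inequality in $L^2(V)$ gives
\begin{equation}\label{eq:rho}
 |V|\,(\varrho(V,Q_K)-s)^2\le\osc^2(K,v).
\end{equation}
With Lemma~\ref{lem:ent}(a) we get $\Ent(K,Q)\lesssim X_K$. With~\eqref{eq:hammer} and~\eqref{eq:flux} we get
\begin{equation}\label{eq:fluxosc}
 \int_K\ph_{|Q_K|}^*\big(\cdot,|A(\cdot,\nabla u)-\mean{A(\cdot,Q_K)}_V|\big)\,dx\lesssim X_K
 \qquad\text{for }K\subset V\subset S_K .
\end{equation}

\emph{The term with $f$.} Testing the equation for $u$ with $f_0$ times the bubble function of $K$ gives $h_K|f_0|\lesssim\mean g_K$, where
\[
 g:=|A(\cdot,\nabla u)-\mean{A(\cdot,Q_K)}_K|+h_K|f-f_0| .
\]
By~\eqref{eq:fluxosc}, $\int_K\ph_{|Q_K|}^*(\cdot,g)\lesssim X_K$. Thus $\int_K\ph^*(\cdot,g)\lesssim1$ by~\eqref{eq:shift}, and Lemma~\ref{lem:key}(b) yields $\int_K\ph_{|Q_K|}^*(\cdot,h_K|f_0|)\lesssim X_K$. Hence
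\begin{equation}\label{eq:feff}
 \int_K\Psi(\cdot,Q_K,h_K|f|)\,dx\lesssim X_K .
\end{equation}

\emph{The jumps.} Let $K$ and $L$ share a face with unit normal $\nu$, and let $U:=K\cup L$. Since $v$ is continuous, $Q_K-Q_L=\xi\otimes\nu$ for some $\xi\in\R^N$. Let $Z$ be equal to $Z_K:=\mean{A(\cdot,Q_K)}_U$ on $K$ and to $Z_L:=\mean{A(\cdot,Q_L)}_U$ on $L$. By~\eqref{eq:hammer}, and by testing the equation with $\xi$ times the bubble function of the face,
\[
 D(Q_K,Q_L;U)\sim|U|\,(Z_K-Z_L)\nu\cdot\xi
 \lesssim\int_U\big(|A(\cdot,\nabla u)-Z|+h_K|f|\big)|\xi|\,dx .
\]
We apply~\eqref{eq:young} with the shift $|Q|$. The integral of $\ph_{|Q|}(\cdot,|\xi|)$ over $U$ is comparable to the left side and can be absorbed. So~\eqref{eq:fluxosc} and~\eqref{eq:feff} give $D(Q_K,Q_L;U)\lesssim X_K+X_L$. By~\eqref{eq:move} this bounds the jump of $F(\cdot,Q)$. Finally, by~\eqref{eq:rho},
\[
 |K|\,|\varrho(K,Q_K)-\varrho(L,Q_L)|^2\lesssim\osc^2(K,v)+D(Q_K,Q_L;L)\lesssim X_K+X_L .\qedhere
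\]
\end{proof}

\begin{theorem}\label{thm:equiv}
Under Assumption~\ref{ass}, all $\T\in\TT$ satisfy
\[
 \mu(\T)^2\sim\|F(\cdot,\nabla u)-F(\cdot,\nabla u_\T)\|_2^2+\osc^2(\T,u_\T)\sim\E(\T)^2 .
\]
\end{theorem}

\begin{proof}
The middle term is at least $\E(\T)^2$. It is at most $c\mu(\T)^2$ by Lemmas~\ref{lem:rel} and~\ref{lem:eff}. In~\eqref{eq:total} it suffices to consider functions $v$ that do at least as well as $v=0$. They satisfy $D(\nabla u,\nabla v)\lesssim1$, so $\nabla v$ is admissible. Lemmas~\ref{lem:best} and~\ref{lem:eff} then give $\mu(\T)\lesssim\E(\T)$.
\end{proof}

\section{Convergence}\label{sec:conv}

Fix a bulk parameter $\theta\in(0,1)$. For $k=0,1,2,\dots$ the adaptive method performs the following steps.
\begin{enumerate}
\item Compute $u_k:=u_{\T_k}$ and $\mu_k:=\mu(\T_k)$.
\item Choose a forest $\M_k$ over $\T_k$ with
\begin{equation}\label{eq:bulk}
 \omega_{\T_k}(\M_k)\ge\theta\,\mu_k^2 .
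\end{equation}
\item Refine $\T_k$ by $\M_k$ to obtain $\T_{k+1}$.
\end{enumerate}
Such a forest exists because the weights add up to $\mu_k^2$. It is not empty, since $\mu_k>0$. If $\ph$ does not depend on $x$, only the elements of $\T_k$ carry weight, and~\eqref{eq:bulk} is D\"orfler's criterion. As in~\cite{DK,CKNS}, we show that a weighted sum of energy error and estimator contracts.

\begin{theorem}[linear convergence]\label{thm:linear}
Let Assumption~\ref{ass} hold. For every $\theta\in(0,1)$ there are $q\in(0,1)$ and $C$ such that for all $j,k\ge0$
\[
 \mu_{k+j}\le Cq^j\mu_k\qquad\text{and}\qquad\E(\T_{k+j})\le Cq^j\,\E(\T_k).
\]
\end{theorem}

\begin{proof}
Let $\T=\T_k$, $\T'=\T_{k+1}$ and $Q=\nabla u_k$, and let $\Gamma,\lambda$ be as in Lemma~\ref{lem:refine}. Since $\M_k\subset\B(\T')\setminus\B(\T)$, the criterion~\eqref{eq:bulk} implies
\[
 \eta_\T^2(\T\setminus\T',Q)+\Gamma\ge\theta\mu_k^2 .
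\]
We use~\eqref{eq:reduce} with $\delta=\lambda\theta/2$, and we set $b:=c_\delta+1$ and
\[
 Y(\T,Q):=\eta_\T^2(\T,Q)+b\Ent(\T,Q),\qquad Y_k:=Y(\T_k,\nabla u_k).
\]
Then $\mu_k^2\le Y_k\le b\mu_k^2$ and
\[
 Y(\T',Q)\le Y_k+\delta\mu_k^2-\lambda\,\eta_\T^2(\T\setminus\T',Q)-\Gamma
 \le\Big(1-\frac{\lambda\theta}{2b}\Big)Y_k .
\]
Lemma~\ref{lem:pert} on $\T'$ gives, for every $\eps>0$,
\[
 Y_{k+1}\le(1+\eps)\,Y(\T',Q)+c_\eps D(\nabla u_{k+1},\nabla u_k).
\]
Let $e_k:=J(u_k)-J(u)$. We choose $\eps$ small and use~\eqref{eq:energy}. This gives $q_0<1$ and $C_0$ with $Y_{k+1}\le q_0Y_k+C_0(e_k-e_{k+1})$. By~\eqref{eq:energy} and Lemma~\ref{lem:rel}, the quantity $\Delta_k:=Y_k+C_0e_k$ is comparable to $Y_k$ and hence to $\mu_k^2$. Therefore
\[
 \Delta_{k+1}\le\Delta_k-(1-q_0)Y_k\le q^2\Delta_k
\]
for some $q<1$. The claim for $\E$ follows from Theorem~\ref{thm:equiv}.
\end{proof}

\subsection{Instance optimality}

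We now also require that the marked forests are not too large. For a fixed constant $C_{\rm m}\ge1$ we assume
\begin{equation}\label{eq:minimal}
 \#\M_k\le C_{\rm m}\,\#\M\quad\text{for every forest $\M$ over $\T_k$ with }\omega_{\T_k}(\M)\ge2\theta\mu_k^2 .
\end{equation}

\begin{remark}
A forest of least cardinality in~\eqref{eq:bulk} satisfies~\eqref{eq:minimal} with $C_{\rm m}=1$. Finding it requires no further discrete solutions. It is a tree approximation problem of the kind studied in~\cite{BD,Bin}, and the slack in~\eqref{eq:minimal} leaves room for near-best algorithms.
\end{remark}

The first lemma adapts an argument of Stevenson~\cite{Ste07}.

\begin{lemma}[refinement]\label{lem:bulk}
There is $C_*\ge1$ such that all $\T\le\T'$ satisfy
\[
 \mu(\T')\lesssim\mu(\T),\qquad
 \mu(\T)^2\le C_*\big(\omega_\T(\RR(\T,\T'))+\mu(\T')^2\big).
\]
\end{lemma}

\begin{proof}
Let $Q=\nabla u_\T$. By Lemma~\ref{lem:pert}, \eqref{eq:reduce} and Lemma~\ref{lem:rel},
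\[
 \mu(\T')^2\lesssim\mu(\T',Q)^2+D(\nabla u_{\T'},Q)\lesssim\mu(\T)^2 .
\]
By~\eqref{eq:keep} and Lemma~\ref{lem:pert},
\begin{align*}
 \mu(\T)^2&\lesssim\eta_\T^2(\T\setminus\T',Q)+\Gamma+\mu(\T',Q)^2\\
 &\lesssim\omega_\T(\RR(\T,\T'))+\mu(\T')^2+D(\nabla u_{\T'},Q).
\end{align*}
The last term is bounded by the first one, again by Lemma~\ref{lem:rel}.
\end{proof}

The second lemma plays the role that the lower diamond estimate has in~\cite{DKS}.

\begin{lemma}[common coarsening]\label{lem:meet}
All $\T_1,\T_2\in\TT$ satisfy
\[
 \mu(\T_1\wedge\T_2)\lesssim\mu(\T_1)+\mu(\T_2).
\]
\end{lemma}

\begin{proof}
Let $\T:=\T_1\wedge\T_2$ and $Q^i:=\nabla u_{\T_i}$. For each $K\in\T$ choose $i(K)$ with $K\in\T_{i(K)}$, and let $Q:=Q^{i(K)}$ on $K$. This field is admissible on $\T$. By Lemma~\ref{lem:rel},
\[
 D(\nabla u,Q)+D(Q^1,Q^2)\lesssim\mu(\T_1)^2+\mu(\T_2)^2 .
\]
In view of Lemma~\ref{lem:best}, it suffices to prove the same bound for $\mu(\T,Q)^2$. Apart from the jumps, all its terms occur in $\mu(\T_1)^2$ or $\mu(\T_2)^2$.

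Let $E=K\cap K'$ be an interior face of $\T$, and let $i=i(K)$ and $j=i(K')$. Then $E$ is also a face of $\T_i$. The element $L\in\T_i$ on the other side of $E$ satisfies $L\subset K'$ and $|L|\sim|K|\sim|K'|$. We insert $F(\cdot,Q_L^i)$ and use~\eqref{eq:move} on $L$ to get
\[
 h_K\int_E|\jump{F(\cdot,Q)}|^2ds\lesssim\eta_{\T_i}^2(K,Q^i)+D(Q^i,Q^j;L).
\]
Between $\varrho(K,Q^i)$ and $\varrho(K',Q^j)$ we insert $\varrho(L,Q^i)$ and $\varrho(L,Q^j)$. By Lemma~\ref{lem:ent}(a),
\[
 |L|\,|\varrho(L,Q^j)-\varrho(K',Q^j)|^2\le\int_L\big(|F(\cdot,Q^j)|-\varrho(K',Q^j)\big)^2dx\le\Ent(K',Q^j).
\]
Hence
\[
 h_K\int_E|\jump{\varrho_\T(Q)}|^2ds\lesssim\eta_{\T_i}^2(K,Q^i)+D(Q^i,Q^j;L)+\Ent(K',Q^j).
\]
Each element has $n+1$ faces, so summing over $E$ proves the claim.
\end{proof}

\begin{theorem}[instance optimality]\label{thm:instance}
Let Assumption~\ref{ass} hold, for example for~\eqref{eq:pde} under~\eqref{eq:log}. Let $\theta\le1/(4C_*)$ and assume~\eqref{eq:minimal}. Then there is $C$ such that for all $k\ge0$ and all $\T\in\TT$ with $C|\T|\le|\T_k|$
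\[
 \|F(\cdot,\nabla u)-F(\cdot,\nabla u_k)\|_2+\osc(\T_k,u_k)\le C\,\E(\T).
\]
In particular, for every $s>0$,
\[
 \sup_{k\ge0}\,(1+|\T_k|)^s\,\E(\T_k)\le C_s\sup_{M\ge0}\,(1+M)^s\min_{|\T|\le M}\E(\T).
\]
\end{theorem}

\begin{proof}
Let $\eps>0$ be a small constant, to be fixed below. By Theorem~\ref{thm:linear} there is an integer $\ell\ge1$ with $\mu_{j+\ell}\le\eps\mu_j$ for all $j$. Suppose that $\T\in\TT$ satisfies $\mu(\T)\le\eps\mu_k$. For $0\le j\le k$ define
\[
 \T_j':=\T_j\vee(\T\wedge\T_{j+\ell}).
\]
Lemmas~\ref{lem:bulk} and~\ref{lem:meet} and the bound $\mu_k\lesssim\mu_j$ give
\[
 \mu(\T_j')\lesssim\mu(\T\wedge\T_{j+\ell})\lesssim\mu(\T)+\mu_{j+\ell}\lesssim\eps\mu_j ,
\]
with constants independent of $\eps$ and $\ell$. We fix $\eps$ so small that $C_*\mu(\T_j')^2\le\mu_j^2/2$. Then Lemma~\ref{lem:bulk} shows that the forest $\RR(\T_j,\T_j')$ has weight at least $\mu_j^2/(2C_*)\ge2\theta\mu_j^2$. By~\eqref{eq:minimal},
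\[
 \#\M_j\lesssim|\T_j'|-|\T_j|=\#\Big(\B(\T)\cap\big(\B(\T_{j+\ell})\setminus\B(\T_j)\big)\Big).
\]
A simplex belongs to $\B(\T_{j+\ell})\setminus\B(\T_j)$ for at most $\ell$ values of $j$. So~\eqref{eq:closure} yields
\[
 |\T_k|<|\T_{k+1}|\le c\sum_{j\le k}\#\M_j\le C_1|\T|
\]
with $C_1$ independent of $k$ and $\T$.

Consequently, $C_1|\T|\le|\T_k|$ implies $\mu_k<\mu(\T)/\eps$. Theorem~\ref{thm:equiv} turns this into the first claim. The second follows by taking $M=|\T_k|/C$.
\end{proof}

\begin{remark}
The term $h_K^m|K|$ is needed only for the small values in Lemma~\ref{lem:freeze}(a). For constant exponents and for the double phase integrand, Assumption~\ref{ass}(b) holds without the lower bound on $t$. In these cases all proofs remain valid with $r^m$ and $h_K^m$ replaced by zero, provided that the method stops when $\mu_k=0$.
\end{remark}

\subsection{H\"older continuous data}

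For H\"older continuous data the oscillation can be bounded a~priori. We can then compare the method with the best quasi-norm error
\[
 \sigma_M(u):=\min_{|\T|\le M}\ \inf_{v\in V(\T)}\|F(\cdot,\nabla u)-F(\cdot,\nabla v)\|_2 .
\]

\begin{corollary}\label{cor:holder}
Consider~\eqref{eq:pde} with $p,f\in C^{0,\alpha}(\overline\Omega)$, $0<\alpha\le1$. Under the hypotheses of Theorem~\ref{thm:instance} there is $C$, depending also on the H\"older norms of $p$ and $f$, such that
\[
 \|F(\cdot,\nabla u)-F(\cdot,\nabla u_k)\|_2\le C\big(\sigma_M(u)+M^{-\alpha/n}\big)
\]
whenever $M\ge1$ and $|\T_k|\ge CM$.
\end{corollary}

\begin{proof}
Let $\beta:=\alpha/n$ and $y(K):=\int_K1+\ph(\cdot,|\nabla u|)\,dx$. We use the partition argument of Birman and Solomjak~\cite{BS}. The simplices of the bisection trees with
\[
 |K|^\beta y(K)^{1+\beta}>M^{-1-2\beta}
\]
form a forest over $\T_0$. Since $y(\Omega)\lesssim1$, at most $c\min\{2^j,\,M(2^{-j}M)^{\beta/(1+\beta)}\}$ of them belong to generation $j$. So the forest has at most $cM$ members.

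We refine $\T_0$ by this forest and take the overlay with a mesh that realizes $\sigma_M(u)$. By~\eqref{eq:closure} and~\eqref{eq:energy}, the resulting mesh $\T$ and the field $Q:=\nabla u_\T$ satisfy $\#\T\lesssim M$ and $D(\nabla u,Q)\lesssim\sigma_M(u)^2$. All $K\in\T$ satisfy $|K|^\beta y(K)^{1+\beta}\le M^{-1-2\beta}$, and in particular $|K|\le1/M$.

For $Q_K\ne0$ and $x,x'\in S_K$, the mean value theorem gives
\begin{align*}
 \big(|F(x,Q_K)|-|F(x',Q_K)|\big)^2
 &\lesssim h_K^{2\alpha}\log^2(\kappa+|Q_K|)\max_{S_K}|F(\cdot,Q_K)|^2\\
 &\lesssim|K|^{2\beta}\big(1+\mean{\ph(\cdot,|Q_K|)}_K\big)^{1+\beta}.
\end{align*}
The last step is immediate for $|Q_K|\le1$, and uses Lemma~\ref{lem:freeze}(b) otherwise. Moreover,
\[
 \int_K1+\ph(\cdot,|Q_K|)\,dx\lesssim y(K)+D(\nabla u,Q;K),\qquad D(\nabla u,Q;K)\lesssim1 .
\]
So the first term of $\osc^2(K,u_\T)$ is at most $cM^{-1-2\beta}+cD(\nabla u,Q;K)$.

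By Lemma~\ref{lem:Psi} and~\eqref{eq:shift}, we have $\Psi(x,Q_K,t)\lesssim t\,(1+\ph(x,|Q_K|))$ for $t\lesssim1$. The other two terms of the oscillation therefore add up to at most $c\max_K(h_K^{1+\alpha}+h_K^m)\lesssim M^{-2\beta}$. Hence $\E(\T)\lesssim\sigma_M(u)+M^{-\beta}$, and Theorem~\ref{thm:instance} applies.
\end{proof}

\appendix
\section{Shifted N-functions}\label{sec:app}

We fix $x$ and omit it from the notation. For $a\ge0$ the shifted function and its conjugate are
\[
 \ph_a(t):=\int_0^t\frac{\ph'(a+s)}{a+s}\,s\,ds,\qquad
 \ph_a^*(t):=\sup_{s\ge0}\big(st-\ph_a(s)\big),
\]
and $\ph^*:=\ph_0^*$. The following standard facts can be found in~\cite{DE,DK,BDK}. Their constants depend only on $\gamma_1$ and $\gamma_2$.

The functions $\ph_a$ and $\ph_a^*$ are convex, and doubling the argument increases them at most by a fixed factor. We have $\ph_a^*\sim(\ph^*)_{\ph'(a)}$ and
\begin{gather}
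 \ph_a(t)\sim t\ph_a'(t)\sim\ph_a^*(\ph_a'(t))\sim\ph(a+t)\frac{t^2}{(a+t)^2},\label{eq:basic}\\
 st\le\delta\,\ph_a(s)+c_\delta\,\ph_a^*(t)\qquad\text{for }\delta>0,\label{eq:young}\\
 \ph_a^*(\lambda\ph'(a))\sim\lambda^2\ph(a)\qquad\text{for }0\le\lambda\lesssim1 .\label{eq:quad}
\end{gather}
For matrices $P,Q$ with $t:=|P|+|Q|>0$ we have
\begin{equation}\label{eq:hammer}
\begin{aligned}
 |F(P)-F(Q)|^2&\sim(A(P)-A(Q)):(P-Q)\sim\ph(t)t^{-2}|P-Q|^2\\
 &\sim\ph_{|Q|}(|P-Q|)\sim\ph_{|Q|}^*(|A(P)-A(Q)|)\\
 &\sim\ph(|P|)-\ph(|Q|)-A(Q):(P-Q)
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:Adiff}
 |A(P)-A(Q)|\sim\ph(t)t^{-2}|P-Q| .
\end{equation}
For all $s\ge0$ the shift can be changed by
\begin{equation}\label{eq:shift}
\begin{aligned}
 \ph_{|P|}(s)&\lesssim\ph_{|Q|}(s)+|F(P)-F(Q)|^2,\\
 \ph_{|P|}^*(s)&\lesssim\ph_{|Q|}^*(s)+|F(P)-F(Q)|^2 .
\end{aligned}
\end{equation}
Theorem~\ref{thm:linear} needs a change of shift with a factor close to one. For this purpose we define $\Psi(Q,0):=0$ and
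\[
 \Psi(Q,t):=t^2\,\frac{(\ph^*)'(|A(Q)|+t)}{|A(Q)|+t}\qquad\text{for }t>0 .
\]

\begin{lemma}\label{lem:Psi}
For all matrices $P,Q$, all $t\ge0$, $\lambda\in[0,1]$ and $\delta>0$,
\begin{enumerate}
\item $\Psi(Q,t)\sim\ph_{|Q|}^*(t)$,
\item $\Psi(Q,\lambda t)\le\lambda\Psi(Q,t)$,
\item $\Psi(P,t)\le(1+\delta)\Psi(Q,t)+c_\delta|F(P)-F(Q)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $\Psi(Q,t)/t$ is the derivative of the convex function $(\ph^*)_{\ph'(|Q|)}$. This gives (a) and (b). By Assumption~\ref{ass}(a), the logarithm of $(\ph^*)'(s)/s$ is a Lipschitz function of $\log s$. So there is $\eps>0$, depending on $\delta$, such that $|A(P)-A(Q)|\le\eps t$ implies $\Psi(P,t)\le(1+\delta)\Psi(Q,t)$. In the opposite case, (a) and~\eqref{eq:hammer} give
\[
 \Psi(P,t)\le c_\eps\,\ph_{|P|}^*(|A(P)-A(Q)|)\le c_\delta|F(P)-F(Q)|^2 .\qedhere
\]
\end{proof}

\end{document}
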